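\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\I}{{\rm I}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

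\title[Hopf's conjecture under almost non-negative curvature]{Holonomy and Hopf's sign conjecture under almost non-negative curvature conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed manifold with almost non-negative curvature operator has non-negative Euler characteristic. No lower volume bound and no upper curvature bound is assumed. This answers a question of Herrmann, Sebastian and Tuschmann.

The result follows from a holonomy principle that survives collapse: the real cohomology of such a manifold is computed by a differential on the invariant forms of a compact group $H\subset \Or(n)$, and the Euler characteristic is the mean value of $\det(1-h)$ over $H$. The same holds under several weaker curvature conditions.

As applications we obtain a non-negatively curved simply connected manifold that does not have almost non-negative curvature operator and, under a weak positivity assumption on the Ricci curvature, a comparison with compact symmetric spaces. We also prove a local version, which applies to the regular and singular fibers of any collapse with a lower bound on the curvature operator.
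\end{abstract}

\maketitle

\section{Introduction and main results}

Closed manifolds with non-negative curvature operator are classified, and it is natural to ask how much of their topology persists if a small amount of negative curvature is allowed. Bamler, Cabezas-Rivas and Wilking \cite[Corollary 3]{BCW} settled this in the non-collapsed case by means of the Ricci flow. They showed that if $\diam(M)\le 1$, $\vol(M)\ge v_0$ and $\Rm\ge-\eps(n,v_0)$, then $M$ also carries a metric with $\Rm\ge0$.

The volume bound cannot be removed from their theorem. Nilmanifolds, and the simply connected torus bundles of Herrmann, Sebastian and Tuschmann \cite{HST}, have almost non-negative curvature operator but no metric with $\Rm\ge 0$. Moreover, a collapsed metric may contain tiny round factors, so that its Ricci flow has no uniform lifespan.

In this paper we show that one of the main ingredients of the classification holds without any volume bound: cohomology is still governed by a holonomy group. We begin with the simplest consequence. Hopf's sign conjecture predicts that non-negative sectional curvature implies $\chi\ge0$, and it was asked in \cite{HST} whether this inequality holds for almost non-negative curvature operator. All manifolds below are connected and of dimension $n\ge2$.

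\begin{mainthm}\label{thm:hopf}
For every $n$ there is an $\eps=\eps(n)>0$ such that each closed Riemannian manifold $(M^n,g)$ with
\[ \Rm_g\cdot\diam_g(M)^2\ge-\eps \]
satisfies $\chi(M)\ge0$.
\end{mainthm}

If $\Rm\ge0$, then the Chern--Gauss--Bonnet integrand is non-negative. The bound $\Rm\ge-\eps$, however, only bounds this integrand from below by a term of order $-\eps|\Rm|^{n/2-1}$, and $|\Rm|$ may be arbitrarily large. Note also that the theorem has no analogue for the Ricci curvature, since connected sums of copies of $S^3\times S^3$ admit metrics with $\Ric>0$ \cite{SY}.

Theorem~\ref{thm:hopf} is a special case of the next result. We write $\I$ for the curvature operator of the unit sphere, $\Lambda=\Lambda^*\R^n$ for the exterior algebra, and $\Lambda^H$ for the subalgebra fixed by a subgroup $H\subset\Or(n)$. Throughout, $\|\cdot\|$ is the $L^2$-norm for the Riemannian measure \emph{normalized to have total mass one}.

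\begin{mainthm}\label{thm:gral}
For every $n$ and $\eta>0$ there is an $\eps=\eps(n,\eta)>0$ with the following property. Let $\mc C$ be the cone of algebraic curvature operators defined by one of these conditions:
\begin{enumerate}[label={\rm(\arabic*)}]
\item non-negative curvature operator,
\item $\lceil n/2\rceil$-non-negative curvature operator (for $n\geq 3$ this includes the $2$-non-negative operators),
\item weakly ${\rm PIC}_1$, if $n=4$,
\item non-negative Weitzenb\"ock operator on forms of all degrees.
\end{enumerate}
Let $(M^n,g)$ be closed with $\diam_g(M)\le1$ and $\Rm_g+\eps\,\I\in\mc C$. Then there are a closed subgroup $H\subset\Or(n)$ and a degree preserving linear injection $\Psi:\Lambda^H\to\Omega^*(M)$ such that:
\begin{enumerate}[label={\rm(\alph*)}]
\item The image of $\Psi$ is a subcomplex of the de Rham complex, and its inclusion induces an isomorphism in cohomology.
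\item There is a measurable orthonormal frame field on $M$ in which
\[ \|\Psi\alpha-\alpha\|+\|\nabla\Psi\alpha\|\le\eta|\alpha|\qquad\text{for all}\quad\alpha\in\Lambda^H. \]
\item If $dh$ is the Haar probability measure of $H$, then
\begin{equation}\label{eq:chi}
\chi(M)=\int_H\det(1-h)\,dh\ \ge\ 0 .
\end{equation}
\end{enumerate}
\end{mainthm}

For $\Rm\ge0$ the theorem of Gallot and Meyer \cite{GM} says that harmonic forms are parallel, and one can take $H$ to be the holonomy group. In the collapsed case the differential induced on $\Lambda^H$ can be non-zero. For example, on a Berger $3$-sphere with short fibers, $\Lambda^H$ is the cohomology algebra of $S^2\times S^1$, and the differential maps the generator of degree one to a multiple of the generator of degree two.

Theorem~\ref{thm:gral} also restricts the intersection form.

\begin{maincor}\label{cor:sign}
There is an $\eps=\eps(n)>0$ such that the following holds for every oriented manifold $M$ that satisfies the assumptions of Theorem~\ref{thm:gral}.
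\begin{enumerate}[label={\rm(\alph*)}]
\item If $\chi(M)=0$, then the signature of $M$ vanishes.
\item If $n=4$ and $\chi(M)\neq0$, then $b_1(M)=0$ and $b_2^\pm(M)\in\{0,1,3\}$.
\end{enumerate}
\end{maincor}

In particular $\CP^2\#\CP^2$, which has a metric of non-negative sectional curvature by Cheeger \cite{Ch}, does not have almost non-negative curvature operator. It is not even almost weakly ${\rm PIC}_1$.

If a definite portion of $M$ has positive Ricci curvature, we can identify the identity component $H^0$ of $H$. The volume is again allowed to be arbitrarily small.

\begin{mainthm}\label{thm:sym}
For every $n$ and $\delta,\eta>0$ there is an $\eps=\eps(n,\delta,\eta)>0$ with the following property. Let $(M^n,g)$ be closed with
\[ \diam_g(M)\le1,\qquad \Rm_g\ge-\eps,\qquad \vol_g\{\Ric_g\ge\delta\}\ge\delta\vol_g(M). \]
Then the group $H$ in Theorem~\ref{thm:gral} can be chosen so that $H^0$ is the holonomy group of a compact simply connected symmetric space $N^n$, and $\Lambda^H\cong H^*(N;\R)^{H/H^0}$. In particular,
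\[ b_p(M)\le b_p(N)\quad\text{for all }p,\qquad\text{and}\qquad\sum_pb_p(M)\le2^{n/2}. \]
If $n=4$ and $M$ is simply connected, then $M$ is homeomorphic to $S^4$, $\CP^2$, $S^2\times S^2$ or $\CP^2\#\overline{\CP}{}^2$.
\end{mainthm}

The bound $2^{n/2}$ is attained by products of $2$-spheres.

We next state a local version of Theorem~\ref{thm:gral}. It concerns an arbitrary collapse with a lower bound on the curvature operator, which is the setting studied by Lott \cite{Lott}.

\begin{mainthm}\label{thm:local}
Let $(M^n_i,g_i,x_i)$ be complete pointed manifolds with $\Rm_{g_i}\ge-1$ that converge to $(X,x)$ in the pointed Gromov--Hausdorff sense. Then there is an $r_0>0$ such that for each $r\in(0,r_0)$ and all $i\ge i_0(r)$ the following holds.

The closed ball $\bar B(x_i,r)$ is a compact topological manifold, possibly with boundary. Its real cohomology is the cohomology of a differential on $(\Lambda^*\R^k)^H$, for some $k\le n$ and some closed subgroup $H\subset\Or(k)$. In particular,
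\[ \chi\big(\bar B(x_i,r)\big)\ge0 . \]
\end{mainthm}

If $X$ is a closed Riemannian manifold, these balls are homotopy equivalent to the fibers of Yamaguchi's fibration \cite{Ya}. In the theorem, $x$ may also be any singular point of $X$.

Finally, a different argument gives a quantitative form of Theorem~\ref{thm:hopf} without a diameter bound.

\begin{mainthm}\label{thm:cover}
For every $n$ there is a constant $C=C(n)$ with the following property. Let $\eps,r>0$ with $\eps r^2\le1$. If a closed manifold $(M^n,g)$ with $\Rm_g\ge-\eps$ can be covered by $L$ balls of radius $r$, then
\[ \chi(M)\ge-C\eps r^2L . \]
\end{mainthm}

Products of a hyperbolic surface with small $2$-spheres show that this is sharp up to the value of $C$. The theorem also implies that manifolds with $\Rm\ge-1$ and $\chi<0$ cannot collapse to a compact space of dimension less than two.

The estimate $b_p\le\binom np$ for almost non-negative curvature operator goes back to Gallot and B\'erard (see \cite{Be}). Petersen and Wink \cite{PW} extended it to condition (2). The Euler characteristic was studied by Chen \cite{Chen}, Chen, Ge and Han \cite{CGH}, Huang and Tan \cite{HT} and Cai \cite{Cai} under additional assumptions, such as $b_1\neq0$, an infinite fundamental group or an upper curvature bound. Almost parallel eigenforms appear in eigenvalue pinching results such as \cite{ACGR}, and small eigenvalues under collapse with bounded curvature were analyzed by Lott \cite{Lott2}. For homogeneous spaces, formula \eqref{eq:chi} is classical (see \cite{GHV}).

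Our results stop short of a diffeomorphism classification of the collapsed manifolds. In particular, we do not know whether $H$ can be chosen connected when $M$ is simply connected, or whether the value $3$ occurs in Corollary~\ref{cor:sign}.

Let us describe the proof of Theorem~\ref{thm:gral}. By the Bochner formula, eigenforms of the Hodge Laplacian with small eigenvalues are almost parallel in $L^2$. We combine \emph{all} of them into a single equivariant map $s$ from the frame bundle to a representation of $\Or(n)$. The Poincar\'e inequality forces $s$ to concentrate near one orbit $\Or(n)/H$, and this defines $H$. The key point is that there is a converse. Every $H$-invariant form $\alpha$ is the value of an equivariant \emph{non-linear} function $\Phi_\alpha$ on the representation. By the chain rule $\Phi_\alpha(s)$ is again almost parallel, so it accounts for a small eigenvalue. Hence the small eigenvalues are counted exactly by $\Lambda^H$, and their alternating count is both $\chi(M)$ and the integral in \eqref{eq:chi}.

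This argument is carried out in section~\ref{sec:hol}. It uses only two integral inequalities, which we recall in section~\ref{sec:ineq}. The global results follow in section~\ref{sec:main}, and in section~\ref{sec:local} we verify the two inequalities on almost convex domains.

\section{Inequalities for differential forms}\label{sec:ineq}

\subsection{Background about Weitzenb\"ock operators and invariant forms}

We identify $\Lambda^2\R^n$ with $\so(n)$, so that the elements $e_i\wedge e_j$, $i<j$, are orthonormal. The Lie algebra $\so(n)$ acts on $\Lambda$ by skew-adjoint derivations. If $\{\xi_a\}$ is an orthonormal basis of $\so(n)$, the Weitzenb\"ock operator of an algebraic curvature operator $R$ is
\[ \mc W(R)=-\sum_{a,b}R(\xi_a,\xi_b)\,\xi_a\xi_b\ :\ \Lambda\to\Lambda . \]
The Hodge Laplacian $\square=dd^*+d^*d$ equals $\nabla^*\nabla+\mc W(\Rm)$; see \cite{Poor,PW}. On $1$-forms $\mc W(R)$ is the Ricci tensor, and on $p$-forms $\mc W(\I)=p(n-p)$. If the $\xi_a$ are eigenvectors of $R$ with eigenvalues $\mu_a$, then
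\begin{equation}\label{eq:squares}
\la\mc W(R)\alpha,\alpha\ra=\sum_a\mu_a|\xi_a\alpha|^2 .
\end{equation}

Each of the conditions (1)--(3) in Theorem~\ref{thm:gral} implies (4). For (1) this is \eqref{eq:squares}. For (2) it follows from \cite{PW}, where it is shown that $\mc W(R)\ge0$ in degrees $p$ and $n-p$ whenever $p\le n/2$ and the sum of the lowest $n-p$ eigenvalues of $R$ is non-negative. Condition (3) implies $\Ric\ge0$, which covers degrees $1$ and $3$. It also implies non-negative isotropic curvature, which in dimension four is equivalent to the non-negativity of the Weitzenb\"ock operators $\frac13\scal-2W^\pm$ on $\Lambda^2_\pm$ (see \cite{MW}). So it suffices to treat case (4).

The sign of the Euler characteristic comes from the following classical fact.

\begin{lem}\label{lem:molien}
If a compact group $H$ acts orthogonally on a Euclidean space $V$, then
\[ \sum_p(-1)^p\dim(\Lambda^pV)^H=\int_H\det(1-h|_V)\,dh , \]
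and the integrand is non-negative.
\end{lem}

\begin{proof}
We have $\dim(\Lambda^pV)^H=\int_H\tr\Lambda^ph\,dh$ and $\sum_p(-1)^p\tr\Lambda^ph=\det(1-h)$. The determinant is a product of factors of the form $0$, $2$ and $|1-e^{i\theta}|^2$.
\end{proof}

\subsection{The Poincar\'e and Gaffney inequalities}

Let $D$ be a compact Riemannian manifold with smooth, possibly empty, boundary and outer unit normal $\nu$. A form $\omega$ is \emph{tangential} if $\iota_\nu\omega=0$ along $\partial D$. We consider $\square$ with absolute boundary conditions, that is, the self-adjoint operator associated with
\[ Q(\omega)=\|d\omega\|^2+\|d^*\omega\|^2 \]
on tangential forms of class $W^{1,2}$. Its spectrum is discrete, and its eigenforms are smooth and tangential. For each $\lambda\ge0$, the sum of the eigenspaces with eigenvalue at most $\lambda$ is a subcomplex of $\Omega^*(D)$ that computes $H^*(D;\R)$. For tangential $\omega$ we have
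\begin{equation}\label{eq:bochner}
\int_D|d\omega|^2+|d^*\omega|^2=\int_D\big(|\nabla\omega|^2+\la\mc W(\Rm)\omega,\omega\ra\big)+\int_{\partial D}\la S\omega,\omega\ra ,
\end{equation}
where $S$ is the shape operator $\nabla\nu$, extended to forms as a derivation. See \cite{Sch} for these facts. As $d\omega$ and $d^*\omega$ are algebraic functions of $\nabla\omega$, we also have, with no curvature assumption,
\begin{equation}\label{eq:trivial}
Q(\omega)\le C(n)\|\nabla\omega\|^2 .
\end{equation}

We call a sequence of such $n$-manifolds $D_i$ \emph{admissible} if there are $C_0<\infty$ and $\eps_i\to0$ such that
\begin{align}
\|\varphi-\bar\varphi\|^2&\le C_0\|\nabla\varphi\|^2 &&\text{for all Lipschitz functions $\varphi$ on $D_i$,}\label{eq:P}\\
\|\nabla\omega\|^2&\le C_0\,Q(\omega)+\eps_i\|\omega\|^2 &&\text{for all smooth tangential forms $\omega$ on $D_i$.}\label{eq:G}
\end{align}
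Here $\bar\varphi$ is the mean value of $\varphi$.

\begin{lem}\label{lem:adm}
Let $M_i$ be closed with $\diam(M_i)\le1$ and $\mc W(\Rm_{g_i}+\eps_i\I)\ge0$, where $\eps_i\searrow0$. Then the sequence $M_i$ is admissible.
\end{lem}

\begin{proof}
We have $\mc W(\Rm_{g_i})\ge-n^2\eps_i$, so \eqref{eq:G} follows from \eqref{eq:bochner}. In degree one the assumption reads $\Ric_{g_i}\ge-(n-1)\eps_i$. So \eqref{eq:P} is the lower bound of Li and Yau \cite{LY1} for the first eigenvalue in terms of the dimension, the diameter and a lower Ricci bound.
\end{proof}

\section{The limit holonomy group}\label{sec:hol}

Let $P\to D$ be the bundle of orthonormal frames and $W$ an orthogonal representation of $\Or(n)$. We view a section $s$ of the associated bundle as an equivariant map $s:P\to W$. If $\Phi:W\to W'$ is equivariant and $K$-Lipschitz, then $\Phi(s)$ is a section of the bundle associated with $W'$. Computing in a parallel frame along a curve, we see that
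\begin{equation}\label{eq:chain}
|\nabla\Phi(s)|\le K|\nabla s| .
\end{equation}
This applies in particular to invariant Lipschitz functions on $W$, which give functions on $D$.

\begin{prop}\label{prop:hol}
Let $D_i$ be an admissible sequence. After passing to a subsequence, there are an integer $m\le2^n$, orthonormal homogeneous elements $w_1,\dots,w_m\in\Lambda$, and $L^2$-orthonormal eigenforms $\omega_{i,1},\dots,\omega_{i,m}$ of $\square$ on $D_i$ with $\deg\omega_{i,j}=\deg w_j$, such that the following holds. Put
\[ w=(w_1,\dots,w_m)\in W:=\Lambda^{\oplus m},\qquad s_i=(\omega_{i,1},\dots,\omega_{i,m}), \]
and let $H\subset\Or(n)$ be the stabilizer and $\mc O\subset W$ the orbit of $w$.
\begin{enumerate}[label={\rm(\roman*)}]
\item The span $A_i$ of the $\omega_{i,j}$ is the sum of all eigenspaces of $\square$ with eigenvalue at most $\tau_i$, for some $\tau_i\to0$.
\item $\|\nabla s_i\|\to0$ and $\|\dist(s_i,\mc O)\|\to0$.
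\item The $w_j$ form a basis of $(\Lambda^*V)^H$ for an $H$-invariant subspace $V\subset\R^n$. If the $D_i$ are closed, one can take $V=\R^n$.
\end{enumerate}
Consequently $\chi(D_i)=\int_H\det(1-h|_V)\,dh\ge0$.
\end{prop}

\begin{proof}
Let $0=\lambda_{i,1}\le\lambda_{i,2}\le\dots$ be the eigenvalues of $\square$ on forms of all degrees, with homogeneous orthonormal eigenforms $\omega_{i,j}$. By a diagonal argument we may assume that, for each $j$, the sequence $\lambda_{i,j}$ converges in $[0,\infty]$ and the degree of $\omega_{i,j}$ is eventually constant.

\smallskip
\emph{Step 1: Concentration on one orbit.}
Let $m$ be any index with $\lambda_{i,m}\to0$, and define $W$ and $s_i$ as above. Then $\|s_i\|^2=m$, and \eqref{eq:G} gives $\|\nabla s_i\|\to0$.

The section $s_i$ induces a map $D_i\to W/\Or(n)$. Let $\sigma_i$ be the push-forward of the normalized volume under this map. The probability measures $\sigma_i$ have bounded second moments, so a subsequence converges weakly to a probability measure $\sigma$. If $F$ is a bounded Lipschitz function on $W/\Or(n)$, then the variance of $F(s_i)$ tends to zero by \eqref{eq:P} and \eqref{eq:chain}. Hence every such $F$ is constant $\sigma$-almost everywhere, and $\sigma$ is the Dirac measure at an orbit $\mc O=\Or(n)w$.

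The function $\dist(s_i,\mc O)$ therefore tends to zero in measure. Its variance tends to zero as well, again by \eqref{eq:P} and \eqref{eq:chain}. So it tends to zero in $L^2$, which is (ii). It follows that $w_j$ is homogeneous of the same degree as $\omega_{i,j}$ and that
\[ \la w_j,w_k\ra=\lim_{i\to\infty}\la\omega_{i,j},\omega_{i,k}\ra_{L^2}=\delta_{jk} . \]
In particular $m\le\dim\Lambda=2^n$.

From now on let $m$ be the \emph{largest} index with $\lambda_{i,m}\to0$. Then $\lambda_{i,m}<\lambda_{i,m+1}$ for large $i$, and (i) holds with $\tau_i=\lambda_{i,m}$.

\smallskip
\emph{Step 2: Proof of {\rm(iii)} for closed manifolds.}
The $w_j$ lie in $\Lambda^H$, so it remains to show that $\dim\Lambda^H\le m$. The orbit $\mc O$ is a compact submanifold of $W$. Let $\pi$ be the nearest point projection from an invariant tubular neighborhood onto $\mc O$; it is smooth and equivariant. Let $\zeta$ be a smooth invariant function with compact support in this neighborhood and $\zeta=1$ on $\mc O$. For $\alpha\in\Lambda^H$ define
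\[ \Phi_\alpha:W\to\Lambda,\qquad\Phi_\alpha(s)=\zeta(s)\,k\alpha\quad\text{if}\quad\pi(s)=kw,\ k\in\Or(n), \]
extended by zero outside the neighborhood. This is well defined because $H$ fixes $\alpha$. The map $\Phi_\alpha$ is smooth, equivariant and compactly supported, and it depends linearly on $\alpha$.

So $\Phi_\alpha(s_i)$ is a smooth form on $D_i$, and \eqref{eq:trivial} and \eqref{eq:chain} give
\begin{equation}\label{eq:small}
Q\big(\Phi_\alpha(s_i)\big)\le C|\alpha|^2\|\nabla s_i\|^2\longrightarrow0 ,
\end{equation}
where $C$ is independent of $i$. The function $\la\Phi_\alpha,\Phi_\beta\ra$ on $W$ is bounded, continuous and invariant, and it equals $\la\alpha,\beta\ra$ on $\mc O$. Thus Step 1 yields
\begin{equation}\label{eq:gram}
\la\Phi_\alpha(s_i),\Phi_\beta(s_i)\ra_{L^2}\longrightarrow\la\alpha,\beta\ra .
\end{equation}
By \eqref{eq:small}, \eqref{eq:gram} and the min-max principle, $\lambda_{i,l}\to0$ for $l=\dim\Lambda^H$. The maximality of $m$ implies $l\le m$.

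\smallskip
\emph{Step 3: Proof of {\rm(iii)} in the presence of a boundary.}
We have to make the test forms tangential. For $s=(s^1,\dots,s^m)\in W$ define a symmetric endomorphism $T(s)\ge0$ of $\R^n$ by
\[ \la T(s)Y,Z\ra=\sum_j\la\iota_Ys^j,\iota_Zs^j\ra , \]
and let $V$ be the image of $T(w)$. It is $H$-invariant. Since $\iota_Yw_j=0$ for all $Y\perp V$, we have $w_j\in(\Lambda^*V)^H$.

Choose a polynomial $f$ with $f(0)=0$ that equals $1$ at the non-zero eigenvalues of $T(w)$. For $\alpha\in(\Lambda^*V)^H$ put
\[ \tilde\Phi_\alpha(s)=\Lambda^*\big(f(T(s))\big)\,\Phi_\alpha(s), \]
where $\Lambda^*(\cdot)$ denotes the induced algebra endomorphism of $\Lambda$. This map is smooth, equivariant and compactly supported. It agrees with $\Phi_\alpha$ on $\mc O$, because $f(T(kw))$ is the orthogonal projection onto $kV$. Hence \eqref{eq:small} and \eqref{eq:gram} hold for $\tilde\Phi_\alpha$.

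Along $\partial D_i$ the eigenforms are tangential, so $T(s_i)\nu=0$. The image of $f(T(s_i))$ is then orthogonal to $\nu$, and therefore $\tilde\Phi_\alpha(s_i)$ is tangential. The min-max principle now gives $\dim(\Lambda^*V)^H\le m$, as required.

\smallskip
Finally, $A_i$ computes $H^*(D_i;\R)$ by (i), and it is isomorphic to $(\Lambda^*V)^H$ as a graded vector space by (iii). The formula for $\chi(D_i)$ follows from Lemma~\ref{lem:molien}.
\end{proof}

\begin{rem}
For the inequality $\chi(M)\ge0$ on a closed manifold of diameter at most one, it is enough to assume $\mc W(\Rm)\ge-\eps(n)$ in \emph{odd} degrees. To see this, apply Step 1 to the odd eigenforms only. It shows that the number of odd eigenvalues tending to zero is at most $\dim(\Lambda^{\rm odd})^H$. Step 2 does not use \eqref{eq:G}, and it produces at least $\dim(\Lambda^{\rm even})^H$ even eigenvalues tending to zero. Counting the eigenvalues below a small fixed number gives $\chi(M_i)\ge\int_H\det(1-h)\,dh\ge0$.
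\end{rem}

\section{Proof of the main results}\label{sec:main}

\subsection{Euler characteristic and signature}

\begin{proof}[{\bf Proof of Theorems \ref{thm:hopf} and \ref{thm:gral}}]
Suppose that Theorem~\ref{thm:gral} fails for some $n$ and $\eta$. Then there are counterexamples $M_i$ for a sequence $\eps_i\searrow0$. By Lemma~\ref{lem:adm} we can apply Proposition~\ref{prop:hol}, and we define $\Psi_i:\Lambda^H\to A_i$ by $\Psi_iw_j=\omega_{i,j}$. Then (a) and (c) hold. Choose a measurable frame field $u_i$ with $|s_i(u_i)-w|=\dist(s_i,\mc O)$. In this frame
\[ \|\Psi_i\alpha-\alpha\|+\|\nabla\Psi_i\alpha\|\le\big(\|\dist(s_i,\mc O)\|+\|\nabla s_i\|\big)|\alpha| . \]
So (b) holds for large $i$, which is a contradiction. Theorem~\ref{thm:hopf} follows by rescaling the diameter to one.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:sign}}]
We may assume that $4$ divides $n$. As before, it suffices to prove the assertions for large $i$ along a sequence of oriented manifolds $M_i$ as in Proposition~\ref{prop:hol}.

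The volume form is harmonic, and there is at most one $w_j$ of degree $n$. After changing a sign and replacing $w$ by another point of $\mc O$, we may therefore assume that, for some $j$, the form $\omega_{i,j}$ is the volume form and $w_j=e_1\wedge\dots\wedge e_n$. Thus $H\subset\SO(n)$, and the frames $u_i$ are positively oriented outside a set whose normalized measure tends to zero.

The Hodge star is a symmetric involution of both $A_i^{n/2}$ and $(\Lambda^{n/2})^H$. By (ii), its matrix in the basis given by the $\omega_{i,k}$ converges to its matrix in the basis given by the $w_k$. So for large $i$ the $\pm1$-eigenspaces on the two sides have the same dimensions. Moreover $*$ interchanges the exact and the coexact part of $A_i^{n/2}$. Hence the signature of $M_i$ equals
\[ \tr\big(*|_{A_i^{n/2}}\big)=\tr\big(*|_{(\Lambda^{n/2})^H}\big)=\int_H\tr\big(*\circ\Lambda^{n/2}h\big)\,dh . \]
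If $\chi(M_i)=0$, then \eqref{eq:chi} shows that every $h\in H$ fixes a unit vector $e$. The reflection in $e^\perp$ commutes with $h$ and anticommutes with $*$. So the last integrand vanishes, which proves (a).

Now let $n=4$ and $\chi(M_i)\ne0$. By \eqref{eq:chi}, $H$ fixes no non-zero vector, so $(\Lambda^1)^H=0$ and $(\Lambda^3)^H=0$. Hence the differential of $A_i$ vanishes, $b_1(M_i)=0$, and $b_2^\pm(M_i)=\dim(\Lambda^2_\pm)^H$. The group $H$ acts on $\Lambda^2_\pm\cong\R^3$ through $\SO(3)$, so its fixed space cannot have dimension two.
\end{proof}

\subsection{Comparison with symmetric spaces}

For a curvature operator $R$ and a subspace $E\subset\so(n)$, let $\tr_ER$ be the trace of the quadratic form $R|_E$. The next lemma uses the averaging idea from Simons' work on holonomy systems \cite{Si}. We stress that the operators $R_i$ are not assumed to be bounded.

\begin{lem}\label{lem:alg}
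Let $H\subset\Or(n)$ be a closed subgroup with Lie algebra $\Lh$. Suppose that there are algebraic curvature operators $R_i\ge0$ with $\Ric(R_i)\ge\delta>0$ and $\tr_{\Lh^\perp}R_i\to0$. Then $H^0$ is the holonomy group of a compact simply connected symmetric space of dimension $n$.
\end{lem}

\begin{proof}
Let $\mc K$ be the closed convex cone of non-negative algebraic curvature operators with image in $\Lh$. It is $H$-invariant. Take an element of maximal rank and average it over $H$. We get an $H$-invariant $R_*\in\mc K$ whose image $\Lh_1$ contains the image of every element of $\mc K$.

Let $V_0$ be the kernel of $\Ric(R_*)$ and $V_1=V_0^\perp$; both are $H$-invariant. As $R_*\ge0$, we have $R_*(e\wedge v)=0$ for all $e\in V_0$ and $v\in\R^n$. Thus $\Lh_1\subset\so(V_1)$.

The tensor $R_*$ is annihilated by its own image. By Cartan's theory (see \cite{He}) it is the curvature tensor of a simply connected symmetric space $N$ with tangent space $V_1$, and $N$ is compact because its Ricci curvature is positive. The linear isometries of $V_1$ that preserve $R_*$ form the isotropy group of $N$, whose Lie algebra is the holonomy algebra $\Lh_1$. Hence the restriction to $V_1$ of any element of $\Lh$ lies in $\Lh_1$, and
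\[ \Lh=\Lh_0\oplus\Lh_1,\qquad\text{where}\qquad\Lh_0=\Lh\cap\so(V_0). \]

It remains to show that $V_0=0$. Suppose not, and let $R_i'\ge0$ be the pull-back of the curvature tensor $R_i$ under the orthogonal projection onto $V_0$. The spaces $V_0\wedge V_1$ and $\so(V_0)\cap\Lh_0^\perp$ are contained in $\Lh^\perp$, so the traces of $R_i$ over them tend to zero. On the other hand,
\[ \delta\le\tr\big(\Ric(R_i)|_{V_0}\big)=2\tr R_i'+\tr_{V_0\wedge V_1}R_i . \]
Therefore $\tr R'_i\ge\delta/4$ for large $i$, and a subsequence of $R_i'/\tr R_i'$ converges to a non-zero element of $\mc K$ with image in $\Lh_0$. This contradicts the choice of $R_*$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:sym}}]
Consider a sequence $M_i$ that satisfies the assumptions with $\eps_i\searrow0$, and apply Proposition~\ref{prop:hol}. It suffices to verify the conclusions for the resulting group $H$ and large $i$.

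Put $R^+=\Rm_{g_i}+\eps_i\I\ge0$, and consider the non-negative function
\[ e_i=\sum_j\la\mc W(R^+)\omega_{i,j},\omega_{i,j}\ra . \]
By \eqref{eq:bochner} its mean value is at most $m(\tau_i+n^2\eps_i)$, which tends to zero. The set $\{\Ric_{g_i}\ge\delta\}$ has normalized measure at least $\delta$. So it contains points $y_i$ at which both $e_i$ and $\dist(s_i,\mc O)$ tend to zero.

Choose a frame at $y_i$ in which the value $s$ of $s_i$ satisfies $\pi(s)=w$, and let $R_i$ be the value of $R^+$ in this frame. For $\xi\in\so(n)$, the equivariance of $\pi$ gives $\xi w=d\pi_s(\xi s)$. The kernel of $\xi\mapsto\xi w$ is $\Lh$. Hence the component $\xi^\perp$ of $\xi$ in $\Lh^\perp$ satisfies
\[ |\xi^\perp|\le C|\xi w|\le C'|\xi s| , \]
with constants independent of $i$. Using an eigenbasis of $R_i$ and \eqref{eq:squares}, we obtain
\[ \tr_{\Lh^\perp}R_i=\sum_a\mu_a|\xi_a^\perp|^2\le (C')^2e_i(y_i)\longrightarrow0 . \]
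So Lemma~\ref{lem:alg} provides the symmetric space $N$. The harmonic forms on $N$ are the parallel ones, which means that $H^*(N;\R)\cong\Lambda^{H^0}$. This gives the description of $\Lambda^H$, and
\[ b_p(M_i)\le\dim(\Lambda^p)^H\le b_p(N). \]

By a theorem of H.~Cartan (see \cite[Vol.~III]{GHV}), the Poincar\'e polynomial of $N$ has the form
\[ \prod_l(1+t^{c_l})\prod_j\frac{1-t^{2d_j}}{1-t^{2a_j}},\qquad c_l\ge3,\quad d_j\ge a_j\ge1 . \]
Its degree is $n=\sum c_l+2\sum(d_j-a_j)$. Since $2\le2^{c_l/2}$ and $d_j/a_j\le2^{d_j-a_j}$, its value at $t=1$ is at most $2^{n/2}$.

If $n=4$, then $N$ is $S^4$, $\CP^2$ or $S^2\times S^2$. For simply connected $M_i$, the proof of Corollary~\ref{cor:sign} then gives $b_2^\pm(M_i)=\dim(\Lambda_\pm^2)^H\le1$. The last assertion follows from Freedman's classification \cite{Fr}.
\end{proof}

\subsection{A heat kernel estimate}

For Theorem~\ref{thm:cover} we use that, by \eqref{eq:squares}, the Hodge Laplacian of a manifold with $\Rm\ge0$ is induced by a diffusion operator on the frame bundle. For the general relation between such operators and Weitzenb\"ock formulas see \cite{ELL}.

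\begin{proof}[{\bf Proof of Theorem \ref{thm:cover}}]
By scaling, assume that $r=1$ and $\eps\le1$. Put $R^+=\Rm_g+2\eps\,\I>0$, viewed as a function on the frame bundle $P$. Let $B_1,\dots,B_n$ be the standard horizontal vector fields on $P$, and let $\xi_a^*$ be the vertical field generated by $\xi_a$. The scalar operator
\[ \mc L=\sum_kB_k^2+\sum_{a,b}R^+(\xi_a,\xi_b)\,\xi_a^*\xi_b^* \]
is elliptic, has no zeroth order term and commutes with the action of $\Or(n)$. By the maximum principle, the smooth integral kernel $K(u,u')$ of $e^{\mc L}$ is non-negative.

The $p$-forms on $M$ are the maps $f:P\to\Lambda^p\R^n$ with $f(uh)=h^{-1}f(u)$. On these maps $\mc L$ acts as
\[ -\big(\nabla^*\nabla+\mc W(R^+)\big)=-\big(\square+2\eps\,p(n-p)\big). \]
The projection onto them is $f\mapsto\int_{\Or(n)}hf(\,\cdot\,h)\,dh$. Let $Z_p$ be the trace of $e^{-\square}$ on $p$-forms. Taking the trace of the composition of $e^{\mc L}$ with this projection, we find
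\begin{equation}\label{eq:trace}
e^{-2\eps p(n-p)}Z_p=\int_P\int_{\Or(n)}K(uh,u)\,\tr\Lambda^ph\ dh\,du .
\end{equation}
The alternating sum of the right-hand sides is the integral of $K(uh,u)\det(1-h)\ge0$. Together with the McKean--Singer formula $\chi(M)=\sum_p(-1)^pZ_p$, this gives
\[ \chi(M)\ge\sum_p(-1)^p\big(1-e^{-2\eps p(n-p)}\big)Z_p\ge-n^2\eps\sum_pZ_p . \]

Since $K\ge0$ and $|\tr\Lambda^ph|\le\binom np$, equation \eqref{eq:trace} also shows that $Z_p\le C(n)Z_0$. As $\Ric_g\ge-(n-1)$, the heat kernel bound of Li and Yau \cite{LY2} and volume comparison yield
\[ Z_0\le C(n)\int_M\frac{d\vol(y)}{\vol B(y,2)}\le C(n)L . \]
For the last inequality, note that $B(y,2)$ contains each unit ball of the covering in which $y$ lies.
\end{proof}

\section{Proof of the local statement}\label{sec:local}

A small ball in a collapsed manifold need not be close to any convex domain. We will replace it by a smooth domain that is almost convex, and absorb the negative part of the boundary term in \eqref{eq:bochner} by a trace inequality.

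\begin{lem}\label{lem:domain}
Let $(M_i^n,g_i,x_i)$ be complete with $\Rm_{g_i}\ge-\eps_i$, where $\eps_i\to0$. Suppose that they converge to a Euclidean cone that is not a point, based at its vertex. Then for large $i$ the ball $\bar B(x_i,1)$ is homeomorphic to a compact connected domain $D_i\subset M_i$ with smooth boundary, and the sequence $D_i$ is admissible.
\end{lem}

\begin{proof}
Put $\rho=d(x_i,\cdot)$. Every point of the cone lies on a ray from the vertex. So if $L_i\to\infty$ slowly enough, then the $1$-Lipschitz function
\[ L_i-\dist\big(\,\cdot\,,M_i\setminus B(x_i,L_i)\big) \]
differs from $\rho$ by $o(1)$ on $B(x_i,5)$. By Hessian comparison, its Hessian on this ball is bounded from below by $-o(1)$ in the barrier sense. The approximation theorem of Greene and Wu \cite{GW} provides numbers $\eta_i\to0$ and smooth functions $b$ on $B(x_i,4)$ with
\[ |b-\rho|\le\eta_i,\qquad|\nabla b|\le2,\qquad\nabla^2b\ge-\eta_i\,g_i . \]

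Let $\frac12\le\rho(y)\le3$, and let $\gamma$ be any unit speed minimizing geodesic from $x_i$ to $y$. The function $b(\gamma(t))+\eta_it^2/2$ is convex. So for large $i$ we have at $y$
\begin{equation}\label{eq:radial}
\la\nabla b,\gamma'\ra\ge\frac{b(y)-b(x_i)}{\rho(y)}-\frac{\eta_i\rho(y)}2\ge1-6\eta_i\ge\frac12 .
\end{equation}
Hence $D_i=\{b\le1\}\cap B(x_i,3)$ is a compact domain with smooth boundary, and
\[ B(x_i,\tfrac34)\subset D_i\subset B(x_i,\tfrac54). \]
The principal curvatures of $\partial D_i$ are at least $-2\eta_i$. By \eqref{eq:radial}, $D_i$ contains every minimizing geodesic from $x_i$ to one of its points; in particular it is connected. By \eqref{eq:radial} and the first variation formula, both $b$ and $\rho$ increase at a definite rate along the flow lines of $\nabla b$ in the annulus $\{\frac12\le\rho\le3\}$. Sliding along these lines gives a homeomorphism $\bar B(x_i,1)\to D_i$.

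Below, $C$ depends only on $n$. We use unnormalized integrals, which does not affect \eqref{eq:P} and \eqref{eq:G}.

\smallskip
\emph{The Poincar\'e inequality.}
For almost every $y\in D_i$ there is a unique minimizing geodesic $\gamma_y:[0,1]\to D_i$ from $x_i$ to $y$. For a smooth function $\varphi$ and $c\in\R$ we have
\[ |\varphi(y)-c|^2\le2\,|\varphi(\gamma_y(\tfrac12))-c|^2+C\int_{1/2}^1|\nabla\varphi|^2(\gamma_y(t))\,dt . \]
By volume comparison, for $t\in[\frac12,1]$ the map $y\mapsto\gamma_y(t)$ pushes the volume measure of $D_i$ forward to a measure of density at most $C$. Integrating over $y$, we get
\[ \int_{D_i}|\varphi-c|^2\le C\int_{B(x_i,3/4)}|\varphi-c|^2+C\int_{D_i}|\nabla\varphi|^2 . \]
Let $c$ be the mean value of $\varphi$ on $B(x_i,\frac34)$. Buser's Poincar\'e inequality on balls \cite{Bu}, whose constant depends only on $n$, the radius and a lower Ricci bound, now gives \eqref{eq:P}.

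\smallskip
\emph{The Gaffney inequality.}
For large $i$ we have $\Delta(\rho^2/2)\le2n$ on $B(x_i,2)$ in the sense of distributions. Let $\varphi$ be Lipschitz on $D_i$, and test this inequality with the function $\varphi^2\min\{1,(1-b)/\tau\}$, extended by zero outside $D_i$. For small $\tau>0$ we obtain
\[ \frac1\tau\int_{\{1-\tau<b<1\}}\varphi^2\rho\,\la\nabla\rho,\nabla b\ra\le C\int_{D_i}\big(\varphi^2+|\nabla\varphi|^2\big). \]
Letting $\tau\to0$ and using \eqref{eq:radial} and the coarea formula, we arrive at the trace inequality
\[ \int_{\partial D_i}\varphi^2\le C\int_{D_i}\big(\varphi^2+|\nabla\varphi|^2\big). \]
We apply it to $\varphi=|\omega|$ for a tangential form $\omega$. In \eqref{eq:bochner} we have $S\ge-2n\eta_i$ and $\mc W(\Rm)\ge-n^2\eps_i$. Therefore
\[ Q(\omega)\ge(1-C\eta_i)\|\nabla\omega\|^2-C(\eps_i+\eta_i)\|\omega\|^2 , \]
which implies \eqref{eq:G}.
\end{proof}

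\begin{proof}[{\bf Proof of Theorem \ref{thm:local}}]
If $X$ is a point, then $\diam(M_i)\to0$ and $\bar B(x_i,r)=M_i$ for large $i$. In this case the claim follows from Theorem~\ref{thm:gral} by rescaling.

Otherwise $X$ is an Alexandrov space of positive dimension, and its tangent cone at $x$ is a Euclidean cone that is not a point \cite{BGP}. Suppose that the theorem fails. Then there are radii $r_j\to0$ such that, for each $j$, the conclusion fails for $\bar B(x_i,r_j)$ for infinitely many $i$. We choose such indices $i_j$ so large that $(M_{i_j},r_j^{-2}g_{i_j},x_{i_j})$ converges to the tangent cone. These metrics satisfy $\Rm\ge-r_j^2$.

By Lemma~\ref{lem:domain}, the balls $\bar B(x_{i_j},r_j)$ are homeomorphic to the members of an admissible sequence. Along a subsequence, Proposition~\ref{prop:hol} shows that their cohomology is computed by a differential on $(\Lambda^*V)^H$ and that their Euler characteristic is non-negative. Replacing $H$ by its image in $\Or(V)$, we obtain the conclusion of the theorem for these balls. This contradiction finishes the proof.
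\end{proof}

\end{document}
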